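# ON THE COHOMOLOGY OF HILBERT MODULAR GROUPS

Claude

*Autonomous unpublished manuscript*

## §0. INTRODUCTION

Let $F$ be a totally real field of degree $n\ge 2$, with ring of integers $O$ and discriminant $D_F$. We determine the integral cohomology of $SL_2(O)$ away from the primes which divide $6D_F$ or the numerator of $\zeta_F(-1)$. Below degree $n$ it is the cohomology of a product of $n$ two-spheres. In degree $n$ it is torsion-free, and above degree $n$ all torsion comes from the cusps. For $n\ge3$ the condition on $\zeta_F(-1)$ is necessary. Theorem 3.3 gives the answer for all congruence subgroups, and also for the cocompact quaternionic lattices in $SL_2(\mathbb R)^d$, after excluding an explicit further set of primes.

Adem and Naffah [AN] handled $SL_2(\mathbb Z[1/p])$ with a tree and a Mayer–Vietoris sequence. Here the tree is replaced by a divisor in the reduction of the quotient variety modulo an auxiliary prime. The main step is Theorem 2.4, which holds for every prime $\ell$ and every level: only Eisenstein systems of Hecke eigenvalues occur in mod $\ell$ cohomology below the middle degree. This proves the vanishing conjecture stated by Caraiani and Tamiozzo [CT]. The proof compares two estimates in certain abelian covers. The divisor forces the low-degree cohomology of such a cover to be small, while a count of relations forces it to be large. Earlier work, and the cases left open, are discussed in the closing remarks.

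## §1. STRATA AND HECKE OPERATORS

Let $B$ be a quaternion algebra over $F$ which is split at exactly $d\ge2$ real places. Write $\nu$ for its reduced norm, $\mathfrak d$ for the product of its finite ramified primes, and $O_B$ for a maximal order. If $B=M_2(F)$ we take $O_B=M_2(O)$. A prime $v$ of $F$ has residue field $k_v$ of order $q_v$. The Galois closure of $F$ is $\tilde F$.

In §1 and §2, $\ell$ is an arbitrary prime and $\chi$ is the cyclotomic character. Let $E/\mathbb Q_\ell$ be a finite extension, enlarged when necessary, with integers $W$, uniformizer $\varpi$ and residue field $\kappa$. Tate twists of coefficients are trivialized.

A *level* is an open subgroup $K=\prod K_v$ of $\hat O_B^\times$ whose elements are congruent to $1$ modulo some integer $N\ge3$. With $\mathcal H$ the upper half plane, put
$$X_K=B^\times_+\backslash \mathcal H^d\times \hat B^\times/K .$$
This is a complex manifold, compact unless $B=M_2(F)$. Its components are indexed by $F_+^\times\backslash\hat F^\times/\nu(K)$. Let $\epsilon_i\in H^2(X_K,E)$ be half the Euler class of the $i$-th summand of the tangent bundle.

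Let $\Sigma$ be a finite set of primes containing the divisors of $\ell\mathfrak d$ and all $v$ with $K_v$ not maximal. The Hecke algebra $\mathbb T^\Sigma=W[T_v,S_v^{\pm1}:v\notin\Sigma]$ acts on the cohomology of $X_K$.

An *auxiliary prime* is an odd rational prime $p$ which splits completely in $F$ and lies below no member of $\Sigma$. An isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$ matches the $d$ split real places with primes $\mathfrak p_1,\dots,\mathfrak p_d$ above $p$. For $I\subset[d]=\{1,\dots,d\}$, let $B_I$ be obtained from $B$ by ramifying in addition at $\mathfrak p_i$ and at the $i$-th real place, for each $i\in I$. Let $X_I$ be its Shimura variety, with the same level away from $p$ and maximal level at $p$. It has dimension $d_I=d-|I|$.

The reduction $Y$ of $X_K$ over $\overline{\mathbb F}_p$ is smooth. It contains the Goren–Oort divisors $Y_1,\dots,Y_d$, which are smooth and projective, meet transversally, and are preserved by the Hecke correspondences away from $p$ ([GO], [TX, §4]). Put
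$$Y_I=\bigcap_{i\in I}Y_i,\qquad Y_\emptyset=Y,\qquad Z_I=\bigcup_{j\notin I}Y_{I\cup\{j\}} .$$

**Proposition 1.1**

Let $\Lambda=W/\varpi^m$.

(a) There are isomorphisms $H^*(Y_I,\Lambda)\cong H^*(X_I,\Lambda)$, and likewise with compact supports, commuting with the Hecke action away from $p$.

(b) The class $e_i\in H^2_c(Y,W)$ of $Y_i$ restricts to a torsion class on $Y_i$. Its image in $H^2(X_K,E)$ is a unit multiple of $(p-1)\epsilon_i$.

(c) The restriction $H^k(Y_I,\Lambda)\to H^k(Z_I,\Lambda)$ is injective for $k<d_I$.

**Proof:** Since $p$ splits completely, the theorem of Tian and Xiao [TX, Theorem 5.2] identifies $Y_I$ equivariantly with the smooth reduction of $X_I$. Then (a) is smooth proper base change. For the Hilbert modular variety itself one uses the toroidal compactifications of [Ra].

Each component of $Y$ is finitely covered by a component of a moduli space of abelian varieties. The automorphic line bundles give classes $\omega_i\in\mathrm{Pic}(Y)\otimes\mathbb Q$ with Chern classes $\pm\epsilon_i$, and their sum is a positive multiple of the Hodge bundle. The divisor $Y_i$ is cut out by a partial Hasse invariant, so that $[Y_i]=(p-1)\omega_i$. On $Y_i$, Frobenius identifies $-p\,\omega_i$ with $\omega_i$, so $\omega_i|_{Y_i}=0$. (See [TX, §§4, 6].) This proves (b).

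The Hodge bundle is ample, so $Z_I$ is an ample divisor on $Y_I$ when $Y_I$ is projective. Its complement is then smooth and affine. Artin's vanishing theorem and duality give $H^k(Y_I,Z_I;\Lambda)=0$ for $k<d_I$.

There remains the case $B=M_2(F)$, $I=\emptyset$. In the minimal compactification $Y^*$, the divisor $Z_\emptyset$ is ample and misses the cusps. Let $j$ be the inclusion of $Y-Z_\emptyset$ in the affine variety $U=Y^*-Z_\emptyset$. Then $H^k(Y,Z_\emptyset;\Lambda)=H^k_c(U,Rj_*\Lambda)$ is dual to $H^{2d-k}(U,j_!\Lambda)$. This vanishes for $k<d$, again by Artin's theorem. ∎

The cohomology of $Z_I$ is computed by the Hecke-equivariant Mayer–Vietoris spectral sequence
$$E_1^{a,b}=\bigoplus_{J\supset I,\ |J-I|=a+1}H^b(Y_J,\Lambda)\ \Longrightarrow\ H^{a+b}(Z_I,\Lambda).\tag{1.2}$$

For $I\neq\emptyset$, an automorphic representation $\pi$ contributing to $H^*(X_I,\overline E)$ is of one of two kinds.

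- It is a character $\psi\circ\nu$. We then put $\rho_\pi=\psi\oplus\psi\chi$.
- It corresponds to a Hilbert cusp form of parallel weight two, special at $\mathfrak p_i$ for $i\in I$. Carayol [Ca] then attaches to it a representation $\rho_\pi$ of $G_F$. This occurs in the Tate module of the Jacobian of a Shimura curve, and is compatible with the local Langlands correspondence away from $\ell$. It is irreducible [Ty].

In both cases $\rho_\pi(\mathrm{Frob}_v)$ has trace $T_v$ and determinant $q_vS_v$ at the good primes $v$.

We next introduce some covers. Let $Q$ be a finite set of primes outside $\Sigma$. For $v\in Q$ let $\Delta_v$ be a quotient of $k_v^\times$ of $\ell$-power order, and put $\Delta=\prod\Delta_v$. Let $K_0(Q)\subset K$ consist of the elements which are upper triangular modulo each $v\in Q$. The ratio of the diagonal entries maps $K_0(Q)$ onto $\Delta$; let $K_1(Q)$ be the kernel. Since $K_1(Q)$ contains the scalars of $K_0(Q)$, the map $X_{K_1(Q)}\to X_{K_0(Q)}$ is a Galois cover with group $\Delta$.

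By a *pseudo-representation* we mean a two-dimensional determinant in the sense of [Ch]. This is a pair of functions $(\mathrm{tr},\det)$ on a group, satisfying the identities of traces and determinants of $2\times2$ matrices. Over an algebraically closed field it comes from a semisimple representation [Ch, Theorem A]. Given one for $G_F$, put
$$f(\sigma)=\chi(\sigma)\,\mathrm{tr}(\sigma)^2-(1+\chi(\sigma))^2\det(\sigma).$$
Over a field, $f(\sigma)=0$ says that the eigenvalues of $\sigma$ have ratio $\chi(\sigma)^{\pm1}$. Fix representatives $g_1,\dots,g_n$ for $G_{\mathbb Q}/G_F$.

**Proposition 1.3**

There is an integer $c$, depending only on $d$, with the following property. Let $A$ be the image of $\mathbb T^{\Sigma\cup Q}[\Delta]$ in the endomorphisms of $\bigoplus_{k<d}H^k(X_{K_1(Q)},\kappa)$. Then there are an ideal $\mathfrak a\subset A$ with $\mathfrak a^c=0$ and a continuous pseudo-representation of $G_F$ over $A/\mathfrak a$ such that:

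(i) $\mathrm{tr}(\mathrm{Frob}_v)=T_v$ and $\det(\mathrm{Frob}_v)=q_vS_v$ for almost all $v$;

(ii) if $\tau$ lies in the inertia group at $v\in Q$ and has image $\delta\in\Delta_v$, then $\mathrm{tr}(\tau)=\delta+\delta^{-1}$ and $\det(\tau)=1$;

(iii) $\big(\prod_{i=1}^n f(g_i^{-1}\sigma g_i)\big)^c=0$ for all $\sigma\in G_{\tilde F}$.

**Proof:** Take an auxiliary prime $p$ for the level $K_1(Q)$. Let $\mathbb T'$ be the subalgebra of $\mathbb T^{\Sigma\cup Q}[\Delta]$ obtained by omitting the primes above $p$. Let $\mathfrak a_p\subset\mathbb T'$ be the annihilator of $\bigoplus_{I\ne\emptyset}H^*(Y_I,E)$. By Poincaré duality $\mathfrak a_p$ is stable under the involution
$$T_v\mapsto T_vS_v^{-1},\qquad S_v\mapsto S_v^{-1},\qquad\delta\mapsto\delta^{-1}.$$
Call a power of $\mathfrak a_p$ *bounded* if its exponent depends only on $d$.

We show by descending induction on $I\neq\emptyset$ that a bounded power kills $H^*(Y_I,\Lambda)$ for all $\Lambda=W/\varpi^m$. In degrees below $d_I$ this follows from 1.1(c), (1.2) and the inductive hypothesis. In degrees above $d_I$ it follows by duality. Now take $m$ large. The torsion of $H^k(Y_I,W)$ is a quotient of $H^{k-1}(Y_I,\Lambda)$, which we use for $k\le d_I$. It also embeds in $H^k(Y_I,\Lambda)$, which we use for $k>d_I$. So a bounded power kills all the torsion, while $\mathfrak a_p$ kills the quotient by torsion. The universal coefficient sequence completes the induction.

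The first step of this argument applies also to $I=\emptyset$. Hence $(\mathfrak a_pA)^c=0$ for some $c$ depending only on $d$.

The ring $\mathbb T'/\mathfrak a_p$ is finite over $W$, and embeds in a product of copies of $\overline E$ indexed by pairs $(\pi,\theta)$. Here $\pi$ is as above and $\theta$ is a character of $\Delta$. By Chebotarev's theorem the $\rho_\pi$ define a pseudo-representation over this ring satisfying (i).

If $(\pi,\theta)$ occurs, then the Iwahori subgroup at $v\in Q$ acts through $\theta$ on a vector of $\pi_v$. So $\rho_\pi$ has semisimplification $\theta\oplus\theta^{-1}$ on inertia at $v$, which gives (ii). Moreover each $\pi$ comes from some $B_I$ with $I\ne\emptyset$, and for $i\in I$ its component at $\mathfrak p_i$ is an unramified character $\mu\circ\nu$. So $\rho_\pi$ has semisimplification $\mu\oplus\mu\chi$ at $\mathfrak p_i$. Consequently
$$\prod_{\mathfrak p\mid p}f(\mathrm{Frob}_{\mathfrak p})=0\quad\text{in }\mathbb T'/\mathfrak a_p .\tag{1.4}$$

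Fix one auxiliary prime $p_0$, put $\mathfrak a=\mathfrak a_{p_0}A$, and use the resulting pseudo-representation over $A/\mathfrak a$. It factors through $\mathrm{Gal}(L/F)$ for some finite Galois extension $L/\mathbb Q$ containing $\tilde F(\zeta_\ell)$. Given $\sigma\in G_{\tilde F}$, choose an auxiliary prime $p$ whose Frobenius in $\mathrm{Gal}(L/\mathbb Q)$ is $\sigma$. The Frobenius elements at the primes of $F$ above $p$ are the $g_i^{-1}\sigma g_i$. By (i), the pseudo-representations attached to $p_0$ and $p$ agree over $A/(\mathfrak a+\mathfrak a_pA)$. So by (1.4) the product in (iii) lies in the image of $\mathfrak a_pA$, and its $c$-th power is zero. ∎

## §2. THE COHOMOLOGY BELOW THE MIDDLE DEGREE

Keep $K$ and $\Sigma$ fixed. Our first estimate says that the group $\Delta$ acts almost trivially in low degrees, however large it is.

**Lemma 2.1**

There is an integer $c'$, independent of $Q$ and of the groups $\Delta_v$, such that $(\delta-1)^{c'}$ kills $H^k(X_{K_1(Q)},\kappa)$ for all $k<d$, $v\in Q$ and $\delta\in\Delta_v$.

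**Proof:** Suppose not. Then for every $m$ we can find $Q_m$, a prime $v_m\in Q_m$ and $\delta_m\in\Delta_{v_m}$ such that $(\delta_m-1)^m\ne0$ in the corresponding ring $R_m=A/\mathfrak a$. In $R=\prod_mR_m$, put $\delta=(\delta_m)$. Since $\delta-1$ is not nilpotent, some prime ideal $\mathfrak P$ does not contain it.

Let $\Omega$ be an algebraic closure of the fraction field of $R/\mathfrak P$. The product of our pseudo-representations comes from a representation
$$\rho:\prod_mG_F\longrightarrow GL_2(\Omega).$$
By (ii), there is an element $\tau$ such that $\rho(\tau)$ has eigenvalues $\delta$ and $\delta^{-1}$.

Let $\mathcal N=\prod_mG_{\tilde F(\zeta_\ell)}$, a normal subgroup of $\prod_mG_{\mathbb Q}$. Let $\mathbf H\subset GL_2^n$ be the Zariski closure of the image of $\mathcal N$ under $h\mapsto(\rho(g_i^{-1}hg_i))_i$. As $\chi$ is trivial modulo $\ell$ on $\mathcal N$, (iii) shows that the function $\prod_i(\mathrm{tr}_i^2-4\det_i)$ vanishes on $\mathbf H$. The identity component $\mathbf H^0$ is irreducible, so one factor, say the $i$-th, vanishes on it.

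Put $u=[\tilde F(\zeta_\ell):F]\cdot[\mathbf H:\mathbf H^0]$. Then $g_i\tau^ug_i^{-1}$ lies in $\mathcal N$ and maps into $\mathbf H^0$. Thus $\rho(\tau)^u$ has equal eigenvalues, that is, $\delta^{2u}=1$ in $\Omega$. As $\Omega$ has characteristic $\ell$, we get $\delta^{u'}=1$ with $u'$ prime to $\ell$. But each $\delta_m$ is unipotent, so $1+\delta+\dots+\delta^{u'-1}$ is a unit of $R$. Hence $\delta-1\in\mathfrak P$, a contradiction. ∎

For the opposite estimate we need a standard fact about Iwahori level. We include a proof which is valid also for $\ell=2$.

**Lemma 2.2**

Let $v\notin\Sigma$ satisfy $q_v\equiv1\bmod\ell$, and let $\alpha\ne\beta$ lie in $\kappa^\times$. Let $M\subset H^j(X_K,\kappa)$ be the generalized eigenspace of $(T_v,S_v)$ for $(\alpha+\beta,\alpha\beta)$. Let $M_\alpha\subset H^j(X_{K_0(v)},\kappa)$ be the generalized eigenspace of $(U_v,S_v)$ for $(\alpha,\alpha\beta)$. Then the transfer maps $M_\alpha$ isomorphically onto $M$.

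**Proof:** Write res and cor for pullback and transfer. Let $s$ be the Iwahori–Hecke operator of the simple reflection, and $w$ the Atkin–Lehner operator. As $q_v=1$ in $\kappa$, the usual relations read
$$s^2=1,\qquad w^2=S_v,\qquad U_v=sw,\qquad T_v=\mathrm{cor}\circ w\circ\mathrm{res},$$
$$\mathrm{res}\circ\mathrm{cor}=1+s,\qquad\mathrm{cor}\circ\mathrm{res}=2,\qquad \mathrm{cor}\circ s=\mathrm{cor}.$$
Put $U'=ws=sU_vs$. Then $U_vU'=S_v$, so $s$ interchanges $M_\alpha$ with the analogous space $M_\beta$. Also $T_v\circ\mathrm{cor}=\mathrm{cor}\circ(U_v+U')$. The generalized eigenspace of $(U_v+U',S_v)$ for $(\alpha+\beta,\alpha\beta)$ is $M_\alpha\oplus M_\beta$. Therefore
$$\mathrm{cor}(M_\alpha)=\mathrm{cor}(M_\alpha\oplus M_\beta)=M\cap\mathrm{im}(\mathrm{cor}).$$
This contains $2M$ and $T_vM$. Since $\alpha\neq\beta$, one of $2$ and $T_v$ is invertible on $M$, so the map is onto. It is injective because $\mathrm{res}(\mathrm{cor}\,x)=x+sx$ with $sx\in M_\beta$. ∎

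Now let $\mathfrak m\subset\mathbb T^\Sigma$ be a maximal ideal with $H^k(X_K,\kappa)_{\mathfrak m}\ne0$ for some $k<d$, and take $k$ minimal. Proposition 1.3 with $Q=\emptyset$ attaches to $\mathfrak m$ a semisimple representation $\bar\rho$ of $G_F$. Enlarge $\kappa$ so that it contains all eigenvalues of $\bar\rho$ and of the Hecke operators.

**Proposition 2.3**

Every element of $\bar\rho(G_{F(\zeta_\ell)})$ has equal eigenvalues.

**Proof:** Put $b_j=\dim H^j(X_K,\kappa)_{\mathfrak m}$. Choose $r>2^{b_{k+1}}$, and choose $m$ with $\ell^m>c'$.

Suppose that some $\sigma\in G_{F(\zeta_\ell)}$ has distinct eigenvalues. Then so does $\sigma^{\ell^m}$, which fixes $\zeta_{\ell^m}$. By Chebotarev's theorem there is a set $Q$ of $r$ primes $v$ with $q_v\equiv1\bmod\ell^m$, such that $X^2-T_vX+S_v$ has distinct roots $\alpha_v,\beta_v$ modulo $\mathfrak m$. Take each $\Delta_v$ of order $\ell^m$.

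Let a subscript $*$ denote localization at the ideal generated by $\mathfrak m\cap\mathbb T^{\Sigma\cup Q}$ and the elements $U_v-\alpha_v$, $S_v-\alpha_v\beta_v$ for $v\in Q$. Applying Lemma 2.2 at each $v\in Q$ in turn gives $\dim H^j(X_{K_0(Q)},\kappa)_*=b_j$. These operators also act at level $K_1(Q)$ and commute with $\Delta$, so we have a spectral sequence
$$H^a\big(\Delta,H^b(X_{K_1(Q)},\kappa)_*\big)\Longrightarrow H^{a+b}(X_{K_0(Q)},\kappa)_* .$$
A non-zero $\kappa[\Delta]$-module has non-zero invariants. Hence the lowest non-zero row is $b=k$, and $M=H^k(X_{K_1(Q)},\kappa)_*$ satisfies
$$\dim M^\Delta=b_k>0,\qquad \dim H^1(\Delta,M)\le b_{k+1}.$$
So the dual $M^\vee$ has a presentation over $\kappa[\Delta]$ with $b_k$ generators and at most $b_{k+1}$ relations.

Write $\kappa[\Delta]=P/(x_1^{\ell^m},\dots,x_r^{\ell^m})$, where $P=\kappa[[x_1,\dots,x_r]]$ and $1+x_i$ generates the $i$-th factor of $\Delta$. Lifting the presentation to $P$ defines a $P$-module $\tilde M\neq0$. By Lemma 2.1, the ideal $\mathfrak b=(x_1^{c'},\dots,x_r^{c'})$ kills $M^\vee$. Therefore
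$$\mathfrak b\tilde M\subset(x_1^{\ell^m},\dots,x_r^{\ell^m})\tilde M\subset(x_1,\dots,x_r)\,\mathfrak b\tilde M ,$$
and $\mathfrak b\tilde M=0$ by Nakayama's lemma. So $\tilde M$ has finite length, and its Fitting ideal has height $r$. But this ideal is generated by at most $2^{b_{k+1}}<r$ minors, which contradicts Krull's height theorem. ∎

By Proposition 2.3, the image of $G_{F(\zeta_\ell)}$ in $PGL_2$ is a finite $\ell$-group. The restriction of $\bar\rho$ to this normal subgroup is semisimple, so it is scalar. Hence $\bar\rho$ has cyclic projective image, and $\bar\rho=\psi\oplus\psi\chi^j$ for some character $\psi$ and integer $j$.

Apply 1.3(iii) to an element $\sigma$ for which $\chi(\sigma)$ generates $\chi(G_{\tilde F})$ modulo $\ell$. It gives $\chi^j=\chi^{\pm1}$ on $G_{\tilde F}$, and by interchanging the two characters we may take the sign to be $+$. If $\ell\nmid D_F$, then $\tilde F\cap\mathbb Q(\zeta_\ell)=\mathbb Q$, so $\chi^j=\chi$.

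Call a maximal ideal *constant* if, for some character $\psi$, it has the eigenvalues $T_v=(1+q_v)\psi(v)$ and $S_v=\psi(v)^2$ for almost all $v$. These are the eigenvalues of locally constant functions. We have proved

**Theorem 2.4**

Let $\ell$ be any prime and $K$ any level. Suppose that $H^k(X_K,\kappa)_{\mathfrak m}\ne0$ for some $k<d$. Then the Galois representation of $\mathfrak m$ is $\psi\oplus\psi\chi^j$, where $\chi^j=\chi$ on $G_{\tilde F}$. In particular it is reducible. If $\ell\nmid D_F$, or if $F/\mathbb Q$ is Galois, then $\mathfrak m$ is constant. ∎

## §3. CALCULATION OF THE INTEGRAL COHOMOLOGY

Let $\Gamma$ be a group of units of norm one in $O_B$ containing the principal congruence subgroup $\Gamma(\mathfrak n)$. We say that $\ell$ is *good* for $\mathfrak n$ if it divides none of the following:

- the integer $6D_F$;
- the numerator of $\zeta_F(-1)$;
- the integers $q_v(q_v^2-1)$, for $v\mid\mathfrak n\mathfrak d$.

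Assume from now on that $\ell$ is good. By Wiles [Wi], the order of $K_2(O)$ is $w_2(F)\,|\zeta_F(-1)|$ up to a power of $2$. Here $w_2(F)$, the order of $H^0(F,\mathbb Q/\mathbb Z(2))$, is divisible only by primes dividing $6D_F$. So $\ell$ does not divide $|K_2(O)|$.

Since $\ell\ge5$ and $\tilde F\cap\mathbb Q(\zeta_\ell)=\mathbb Q$, infinitely many rational primes split completely in $F$ and are $\not\equiv0,\pm1\bmod\ell$. Choose an odd one, $p'$, and put $\mathfrak n'=p'\mathfrak n$. Then $\Gamma'=\Gamma(\mathfrak n')$ is a torsion-free normal subgroup of $\Gamma$, of index prime to $\ell$.

By Chevalley's theorem [Cv] there is an integer $N'$, prime to $\ell\mathfrak n'\mathfrak d$, such that every unit $\equiv1\bmod N'$ is the square of a unit $\equiv1\bmod\mathfrak n'$. Put
$$K=\{g\in\hat O_B^\times:\ g\equiv1\bmod\mathfrak n',\ \ \nu(g)\equiv1\bmod N'\}.$$
The identity component of $X_K$ is then $\Gamma'\backslash\mathcal H^d$, a classifying space for $\Gamma'$.

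Finally choose an auxiliary prime $p\not\equiv\pm1\bmod\ell$, and omit the primes above $p$ from the Hecke algebra.

**Lemma 3.1**

Let $\pi$ contribute to $H^*(X_I,\overline E)$, with $I\ne\emptyset$. If its eigenvalues belong to a constant maximal ideal, then $\pi$ is a character.

**Proof:** Otherwise $\rho_\pi$ is irreducible. By Ribet's lemma [Ri] it has a lattice whose reduction is a non-split extension
$$0\to\psi\to V\to\psi\chi\to0 .$$
This gives a non-zero class $\xi\in H^1(F,\kappa(-1))$. We examine it at each prime $v$.

If $v\mid p\,\mathfrak n'\mathfrak d$, then $q_v^2\not\equiv1\bmod \ell$. Local duality and the local Euler characteristic formula give $H^1(F_v,\kappa(-1))=0$.

For any other $v\nmid\ell$, the group $K_v$ contains $SL_2(O_v)$. So $\pi_v$ is a twist of an unramified representation, inertia acts on $V$ by scalars, and $\xi$ is unramified at $v$.

If $v\mid\ell$, then $\pi_v$ is unramified, and the Shimura curve can be taken to have good reduction at $v$. So $V$ comes from a finite flat group scheme over $O_v$, which is absolutely unramified. Also $\psi^2$ is unramified at $v$. If $\psi$ were ramified, it would equal $\chi^{(\ell-1)/2}$ on inertia. By Raynaud [Ry], the only $\mathbb F_\ell$-valued characters of inertia which can occur are $1$ and $\chi$, and $\ell\geq5$. Hence $\psi$ is unramified. Again by [Ry], the subgroup scheme belonging to $\psi$ is étale and the quotient is multiplicative. The identity component therefore splits the extension, so $\xi$ is trivial at $v$.

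Thus $\xi$ is unramified outside $\ell$ and locally trivial at $\ell$. By Poitou–Tate duality, the group of such classes is dual to a subgroup of $H^2(O[1/\ell],\kappa(2))$. By Tate [Ta], the latter group is $K_2(O)\otimes\kappa=0$. This is a contradiction. ∎

Let $H^*(\ )_0$ denote the sum of the localizations at the constant maximal ideals. The set of these ideals is stable under the involution of §1. So Poincaré duality holds for $H^*(Y_I,\kappa)_0$ when $I\ne\emptyset$. By Lemma 3.1 and Matsushima's formula [MS], $H^*(Y_I,E)_0$ then has the Betti numbers of $h$ copies of $(S^2)^{d_I}$, where $h$ is the number of components of $Y$.

Let $C_I$ be the free graded $H^0(Y,\kappa)$-module on the monomials $e_J=\prod_{j\in J}e_j$ with $J\subset[d]-I$. It has these same Betti numbers. Multiplication by $e_j$ commutes with the Hecke operators, so restriction defines a map
$$\gamma_I:C_I\to H^*(Y_I,\kappa)_0 .$$

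**Proposition 3.2**

If $I\ne\emptyset$, then $\gamma_I$ is bijective and $H^*(Y_I,W)_0$ is torsion-free. The map $\gamma_\emptyset$ is bijective in degrees below $d$. The number of points of $Y_{[d]}$ on each component of $Y$ is prime to $\ell$.

**Proof:** The finite set $Y_{[d]}$ is non-empty and Hecke-stable. The Hecke correspondences act transitively on the components of $Y$, so $Y_{[d]}$ meets every component. Thus $\gamma_{[d]}$ is injective. It is bijective because $H^0(Y_{[d]},W)_0$ is free of rank $h$. The duality pairing on its image is perfect. In the basis given by the components it is diagonal, and its entries are the numbers of points. This proves the last assertion.

We now use descending induction on $I$. Let $J\supsetneq I$ and $j\in J$. The restriction of $e_j$ to $Y_J$ is a torsion element of $H^2(Y_J,W)_0$ by 1.1(b), so it is zero. Hence the maps $\gamma$ carry the complex
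$$C_I\to\bigoplus_{j\notin I}C_{I\cup\{j\}}\to\dots\to C_{[d]}$$
to the complex of restriction maps. Here each arrow is a signed sum of projections, which kill the monomials involving the new index.

This complex splits according to the monomials $e_J$. The summand of $e_J$ is the augmented cochain complex of the simplex on $[d]-I-J$, with coefficients in $H^0(Y,\kappa)$. It is exact unless that set is empty. So the constant part of (1.2) collapses, and the composite
$$C_I^b\to H^b(Y_I,\kappa)_0\to H^b(Z_I,\kappa)_0$$
is bijective for $b<2d_I$. By 1.1(c), $\gamma_I$ is bijective for $b<d_I$. This settles the case $I=\emptyset$.

Suppose $I\ne\emptyset$. We have just seen that $\gamma_I$ is injective for $b<2d_I$. It is injective for $b=2d_I$ as well, because the top monomial is the class of $Y_{[d]}$. Its source and target have the same dimension for $b<d_I$, and by duality also for $b>d_I$. They have the same Euler characteristic, namely that of $H^*(Y_I,E)_0$, so their dimensions agree for $b=d_I$ too. Thus $\gamma_I$ is bijective. The Betti numbers over $\kappa$ and over $E$ now agree, so there is no torsion. ∎

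By Theorem 2.4, all of $H^k(X_K,\kappa)$ lies in the constant part when $k<d$. So, on the identity component $X$, the monomials $e_J$ with $2|J|=k$ form a basis of $H^k(X,\kappa)$. They lift to $W$, so the Bockstein maps vanish in these degrees. It follows that $H^k(X,W)$ is torsion-free for $k\le d$, and has the monomials as a basis for $k<d$. In particular $H^2(X,W)$ is torsion-free. By 1.1(b), $e_i$ is therefore a unit multiple of $\epsilon_i$, now viewed as the pullback of a generator of $H^2(BSL_2(\mathbb R),\mathbb Z)$.

Next let $k>d$. Then $H^k_c(X,W)\cong H_{2d-k}(X,W)$ is free and dual to $H^{2d-k}(X,W)$. Suppose $|J|+|J'|=d$. If $J$ and $J'$ are complementary, the intersection number $e_J\cdot e_{J'}$ is a unit by Proposition 3.2. Otherwise it is zero, since each $e_j^2$ is torsion by 1.1(b). So the monomials form a basis of $H^k_c(X,W)$. This finishes the compact case.

If $B=M_2(F)$ and $n<k<2n$, pairing with the complementary monomials, which have compact support, splits the map $H^k_c(X,W)\to H^k(X,W)$. Let $\partial X$ be the Borel–Serre boundary. Its components are closed orientable $(2n-1)$-manifolds, and are classifying spaces for the cusp stabilizers. The long exact sequence of the boundary breaks up into split exact sequences
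$$0\to H^k_c(X,W)\to H^k(X,W)\to H^k(\partial X,W)\to0\qquad(n<k<2n-1)$$
and
$$0\to H^{2n-1}(X,W)\to H^{2n-1}(\partial X,W)\to W\to0 .$$

Finally we take invariants under $\Gamma/\Gamma'$. This group has order prime to $\ell$, preserves orientations, and fixes the $\epsilon_i$. Let $P^k$ be the free $\mathbb Z_\ell$-module on the products $\epsilon_J=\prod_{j\in J}\epsilon_j$ with $2|J|=k$. It has rank $\binom d{k/2}$ for even $k$, and is zero for odd $k$. We arrive at the main result.

**Theorem 3.3**

Let $\Gamma$ be a group of units of norm one in $O_B$ containing $\Gamma(\mathfrak n)$, and let $\ell$ be good for $\mathfrak n$.

If $B$ is a division algebra, then $H^*(\Gamma,\mathbb Z_\ell)$ is torsion-free, and $H^k(\Gamma,\mathbb Z_\ell)=P^k$ for all $k\ne d$.

If $\Gamma\subset SL_2(O)$, and $\Gamma_1,\dots,\Gamma_t$ are the stabilizers of representatives of its cusps, then
$$H^k(\Gamma,\mathbb Z_\ell)\cong\begin{cases}P^k&\text{if }k<n;\\ \text{a free }\mathbb Z_\ell\text{-module}&\text{if }k=n;\\ P^k\oplus\bigoplus_{j=1}^tH^k(\Gamma_j,\mathbb Z_\ell)&\text{if }n<k<2n-1;\\ \mathbb Z_\ell^{\,t-1}&\text{if }k=2n-1;\\ 0&\text{if }k\ge2n.\end{cases}$$
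∎

The rank in the middle degree is the rational Betti number, which is classical ([MS], [Ha]). Each $\Gamma_j$ is an extension of a subgroup of finite index in $O^\times$ by $\mathbb Z^n$.

The tree method of [AN] now carries the low-degree calculation over to rings of $S$-integers.

**Corollary 3.4**

If $\ell$ is good for $\mathfrak n$, then $H^k(SL_2(O[1/\mathfrak n]),\mathbb Z_\ell)$ is $P^k$ for $k<n$, and is torsion-free for $k=n$.

**Proof:** The group acts on the product of the trees of the $SL_2(F_v)$, $v\mid\mathfrak n$, with a cube as fundamental domain. The stabilizer of each face of this cube contains $\Gamma_0(\mathfrak n)$ with index dividing $\prod(q_v+1)$. So its mod $\ell$ cohomology injects into that of $\Gamma_0(\mathfrak n)$. By Theorem 3.3 it has the $\epsilon_J$ as a basis in degrees below $n$.

The corresponding rows of the equivariant spectral sequence are cochain complexes of the cube with constant coefficients. Hence the $\epsilon_J$ form a basis of the mod $\ell$ cohomology of the whole group in degrees below $n$. They are integral classes, so the Bockstein argument applies as before. ∎

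We also obtain a criterion of Kummer's type.

**Corollary 3.5**

Let $n\ge3$ and $\ell\nmid6D_F$. Then $H_k(SL_2(O),\mathbb Z)$ has $\ell$-torsion for some $k<n$ if and only if $\ell$ divides the numerator of $\zeta_F(-1)$. In that case there is $\ell$-torsion in degree $2$.

**Proof:** One direction is Theorem 3.3. For the other, suppose that $\ell$ divides the numerator, and hence $|K_2(O)|$. The Steinberg group $St_2(O)$ maps onto $SL_2(O)$ [Va], and its kernel $K_2(2,O)$ maps onto $K_2(O)$ [vdK]. There is an exact sequence
$$H_2(SL_2(O),\mathbb Z)\to K_2(2,O)/[St_2(O),K_2(2,O)]\to St_2(O)^{ab}.$$
Conjugation by $\mathrm{diag}(-1,1)$ lifts to the involution $x_{ij}(a)\mapsto x_{ij}(-a)$ of $St_2(O)$. This acts by $-1$ on $St_2(O)^{ab}$ and trivially on $K_2(O)$. So the invariant part of $H_2(SL_2(O),\mathbb Z[1/2])$ maps onto $K_2(O)[1/2]$.

Theorem 3.3, applied at any good prime, shows that $H^2(SL_2(O),\mathbb Q)$ is spanned by the $\epsilon_i$. The involution acts on these by $-1$. The invariant part is therefore finite, and its order is divisible by $\ell$. ∎

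For example, let $F=\mathbb Q(\cos 2\pi/11)$, so that $n=5$, $D_F=11^4$ and $\zeta_F(-1)=-20/33$. With $330$ inverted, the homology of $SL_2(O)$ in degrees $0,\dots,4$ is free of ranks $1,0,5,0,10$. The integral $H_2$ contains $5$-torsion.

*Remarks*:

The closest earlier result is that of Caraiani and Tamiozzo [CT], which improves on Dimitrov [Di]. For odd $\ell$ they show that the mod $\ell$ cohomology of a Hilbert modular variety, localized at $\mathfrak m$, lies in the middle degree when $\bar\rho$ has non-solvable image. They state the conjecture that irreducibility suffices. This follows from Theorem 2.4 by Poincaré duality, since the cohomology of the cusps carries only reducible systems of eigenvalues.

Their method, like the general vanishing theorem of Yang and Zhu [YZ], needs an auxiliary prime at which $\bar\rho$ is generic. An example of Calegari, recorded in [CT], shows that an irreducible $\bar\rho$ need not have a split prime of this kind. A constant ideal has no generic prime at all. Pan [Pa] studies completed cohomology below the middle degree.

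Several ingredients are borrowed.

- Affine strata are used to control torsion in [Bo] and [CT]. Goren–Oort strata are used to attach Galois representations to torsion classes in [ERX].
- Annihilation with a bounded exponent, in the spirit of Proposition 1.3, is proved for unitary Shimura varieties in [AHTW].
- The covers of §1 are those of Taylor and Wiles [TW]. Bounding the codimension of a module by the size of a presentation is familiar from [CG].
- Lemma 3.1 is an application of Ribet's method.

To my knowledge, Lemma 2.1, its use in Proposition 2.3, and the resulting Theorems 2.4 and 3.3 are new.

The calculation does not cover the primes that are not good, in particular $2$ and $3$. At those primes Theorem 2.4 restricts the Hecke eigenvalues but does not give the groups. The method also requires $d\ge2$. So it does not settle the question with which [AN] ends, the full integral cohomology of $SL_2(\mathbb Z[1/N])$.

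## REFERENCES

[AHTW] L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at p*, arXiv:2607.11763.

[AN] A. Adem, N. Naffah, *On the cohomology of $SL_2(Z[1/p])$*, LMS Lecture Notes 252 (1998).

[Bo] P. Boyer, *Sur la torsion dans la cohomologie des variétés de Shimura de Kottwitz–Harris–Taylor*, J. Inst. Math. Jussieu 18 (2019).

[Ca] H. Carayol, *Sur les représentations ℓ-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. ENS 19 (1986); *Sur la mauvaise réduction des courbes de Shimura*, Compositio Math. 59 (1986).

[CG] F. Calegari, D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[Ch] G. Chenevier, *The p-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, LMS Lecture Notes 414 (2014).

[CT] A. Caraiani, M. Tamiozzo, *On the étale cohomology of Hilbert modular varieties with torsion coefficients*, Compositio Math. 159 (2023).

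[Cv] C. Chevalley, *Deux théorèmes d'arithmétique*, J. Math. Soc. Japan 3 (1951).

[Di] M. Dimitrov, *Galois representations modulo p and cohomology of Hilbert modular varieties*, Ann. Sci. ENS 38 (2005).

[ERX] M. Emerton, D. Reduzzi, L. Xiao, *Galois representations and torsion in the coherent cohomology of Hilbert modular varieties*, arXiv:1307.8003.

[GO] E. Goren, F. Oort, *Stratifications of Hilbert modular varieties*, J. Algebraic Geom. 9 (2000).

[Ha] G. Harder, *On the cohomology of SL(2,O)*, in Lie Groups and Their Representations (1975).

[MS] Y. Matsushima, G. Shimura, *On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes*, Ann. of Math. 78 (1963).

[Pa] L. Pan, *Completed cohomology of Hilbert modular varieties below middle degree*, arXiv:2609.27310.

[Ra] M. Rapoport, *Compactifications de l'espace de modules de Hilbert–Blumenthal*, Compositio Math. 36 (1978).

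[Ri] K. Ribet, *A modular construction of unramified p-extensions of $\mathbb Q(\mu_p)$*, Invent. Math. 34 (1976).

[Ry] M. Raynaud, *Schémas en groupes de type (p,…,p)*, Bull. SMF 102 (1974).

[Ta] J. Tate, *Relations between $K_2$ and Galois cohomology*, Invent. Math. 36 (1976).

[TW] R. Taylor, A. Wiles, *Ring-theoretic properties of certain Hecke algebras*, Ann. of Math. 141 (1995).

[TX] Y. Tian, L. Xiao, *On Goren–Oort stratification for quaternionic Shimura varieties*, Compositio Math. 152 (2016).

[Ty] R. Taylor, *On Galois representations associated to Hilbert modular forms II*, in Elliptic Curves, Modular Forms and Fermat's Last Theorem (1995).

[Va] L. Vaserstein, *On the group $SL_2$ over Dedekind rings of arithmetic type*, Mat. Sb. 89 (1972).

[vdK] W. van der Kallen, *Stability for $K_2$ of Dedekind rings of arithmetic type*, Lecture Notes in Math. 854 (1981).

[Wi] A. Wiles, *The Iwasawa conjecture for totally real fields*, Ann. of Math. 131 (1990).

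[YZ] X. Yang, X. Zhu, *On the generic part of the cohomology of Shimura varieties of abelian type*, arXiv:2505.04329.
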